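\documentclass[twoside, centertags]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\cross}{cr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[Realization of cycles by finite coverings]{On the realization of cycles by finite coverings of a fixed manifold}
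\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $n \geq 2$ there is a closed oriented smooth manifold whose finite coverings realize $k(n)z$ for every integral homology class $z$ of degree $n$, where $k(n)$ is the \emph{optimal} multiplicity in Steenrod's problem. There is also a closed smooth manifold whose finite coverings realize every mod $2$ class of degree $n$. In particular, for $n \leq 6$, a single manifold virtually $1$-dominates all closed oriented $n$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the multiplicity with which homology classes can be realized by the finite coverings of a single manifold. We begin with the classical background.

\medskip

\noindent A class $z \in H_n(X;\ZZ)$ is \emph{realized} by a closed oriented smooth manifold $N$ if $z = f_*[N]$ for some map $f \colon N \to X$. For mod $2$ classes, one omits the orientation. Steenrod's problem asks which classes can be realized. A second problem, posed by Carlson--Toledo \cite{CT} in terms of maps of non-zero degree, asks for a small family of manifolds which suffices to realize a non-zero multiple of every class. The following is known about these two problems.
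\begin{itemize}
\item[(A)] Every mod $2$ class is realizable. There is a least positive integer $k(n)$ such that $k(n)z$ is realizable for all $X$ and all $z \in H_n(X;\ZZ)$, and $k(n) = 1$ exactly when $n \leq 6$ (Thom \cite{Th}). The number $k(n)$ is odd; see \cite[Section 1]{Ga3} for Buchstaber's upper bound.
\item[(B)] In each dimension $n$ there is a closed oriented manifold, the Tomei manifold, whose finite coverings realize \emph{some} non-zero multiple of every integral class of degree $n$ (Gaifullin \cite{Ga1}). Manifolds with this property are called \emph{URC-manifolds}, and many more are constructed in \cite{Ga2, Ga3}. The multiple depends on the class, and the construction gives no effective estimate for it, as is pointed out in \cite[Section 1]{Ga3}.
\item[(C)] Every closed oriented hyperbolic $3$-manifold $M$ \emph{virtually $1$-dominates} every closed oriented $3$-manifold $N$, that is, a finite covering of $M$ admits a map of degree one to $N$ (Liu--Sun \cite{LS}). This answered a question of Sun \cite[Question 1.7]{Su}, who had obtained degree two.
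\end{itemize}
Thus (A) controls the multiplicity but not the manifold, (B) controls the manifold but not the multiplicity, and (C) controls both in dimension $3$. This leaves the following question:
\begin{equation} \label{question} \tag{$\ast$}
\parbox{0.85\textwidth}{\emph{Are the multiplicities in Thom's theorem attained by the finite coverings of a single $n$-manifold?}}
\end{equation}
For $n \geq 4$, we have not found in the literature any bound on the multiplicity in (B) which is independent of the class, nor a version of (B) for mod $2$ classes. We note that the Tomei manifolds do not answer \eqref{question} in these dimensions (see Subsection \ref{other-urc}).

\medskip

Our main result (Theorem \ref{main}) is that the answer to \eqref{question} is affirmative for every $n \geq 2$, both for integral and for mod $2$ classes. In particular, there are manifolds of dimensions $4$, $5$ and $6$ which virtually $1$-dominate all closed oriented manifolds of the same dimension (Corollary \ref{domination}). For $n \geq 7$ we obtain virtual domination with degree $k(n)$. This is optimal for arbitrary homology classes, but we do not decide whether it can be improved for fundamental classes of manifolds.

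The main result is deduced from a statement with multiplicity one (Theorem \ref{universal}): there are a finite complex $K$ and a class $\kappa \in H_n(K;\ZZ)$ such that every integral class of degree $n$ is the image of the transfer of $\kappa$ to a finite covering of $K$. The proof is a compactness argument in three steps. Suppose given a sequence of classes $z_i \in H_n(X_i;\ZZ)$, and write $Q = \Omega^{\infty}\Sigma^{\infty}$. First, we show that infinitely many of the $z_i$ are the homology suspensions of the components of \emph{one} homology class of a product $\prod QX_i$ (Theorem \ref{suspension}). This is the main step, and it rests on the degeneration in homology of the Goodwillie tower of $\Sigma^{\infty}\Omega^{\infty}$ at an ultraproduct of suspension spectra. Second, when the $X_i$ are aspherical, $\prod Q(X_{i+})$ is the group completion of a product of groupoids of finite coverings (Theorem \ref{products}). Third, the group completion theorem lifts our class to a finite complex which carries an actual covering for each $i$, and the homology suspension is then computed by the transfers of these coverings. Such a passage from a group completion to actual families over a finite complex appears, in a finer form involving acyclic maps, in the work of Hausmann--Vogel \cite{HV}, and together with transfer maps in that of Raptis \cite{Ra}. We will only need its homological form.

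\medskip

\noindent \textbf{Organization of the paper.} Section 2 treats the group completion of an infinite product of symmetric monoidal groupoids. In Section 3, we study the extended powers of an ultraproduct of chain complexes and prove the surjectivity of the homology suspension. These two sections are independent of each other. They are combined in Section 4, which contains the proofs of Theorems \ref{universal} and \ref{main}. Section 5 discusses what remains open and a consequence for arbitrary URC-manifolds. Throughout, $\Lambda$ denotes $\ZZ$ or $\ZZ/r$ with $r \geq 2$.

\section{Group completion and infinite products}

\subsection{Recollections} Let $(\Sc, \oplus)$ be a small symmetric monoidal groupoid. We always assume that the translation functors $s \oplus -$ are faithful. Quillen's category $\Sc^{-1}\Sc$ has as objects the pairs $(a,b)$ of objects of $\Sc$, and a morphism $(a,b) \to (a',b')$ is an isomorphism class of triples $(s,\ s \oplus a \cong a',\ s \oplus b \cong b')$. This is a symmetric monoidal category, and its classifying space $K(\Sc) := B(\Sc^{-1}\Sc)$ is a group-like $E_{\infty}$-space. The construction $\Sc \mapsto \Sc^{-1}\Sc$ commutes with arbitrary products of categories.

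\begin{theorem}[Quillen] \label{completion}
The canonical map $B\Sc \to K(\Sc)$ induces an isomorphism $H_*(B\Sc;\Lambda)[(\pi_0 \Sc)^{-1}] \cong H_*(K(\Sc);\Lambda)$.
\end{theorem}
\begin{proof}
See \cite{Gr} for $\Lambda = \ZZ$. The other cases follow by universal coefficients.
\end{proof}

We will show that $K$ commutes with infinite products. Results of this kind go back to Carlsson \cite{Ca}, and the idea of proving them by shortening diagrams is used by Kasprowski--Winges \cite{KW} for exact categories. We include a proof of the version that we need.

\subsection{Diagrams on the torus} \label{torus} Fix $\ell \geq 0$ and let $T = \mathbb{R}^{\ell}/\ZZ^{\ell}$. For $s \geq 1$, let $P_s$ be the poset of cells in the subdivision of $T$ into cubes of side $2^{-s}$. We identify $BP_s$ with $T$ by barycentric subdivision. There are two order-preserving maps
$$c,\ m \colon P_{s+1} \to P_s.$$
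The map $c$ sends a cell to the smallest cell of $P_s$ containing it, and $Bc$ is homotopic to the identity. The map $m$ is multiplication by $2$, and $Bm$ is a finite covering. We also write $c$ for the iterates of $c$.

\begin{lemma} \label{approximation}
For every small category $\D$, realization defines a bijection
$$\colim_{s} \pi_0 \Fun(P_s, \D) \longrightarrow [T, B\D],$$
where the colimit is formed along the maps $c^*$.
\end{lemma}
\begin{proof}
This is a form of simplicial approximation. Suppose first that $\D$ is a finite poset, topologized so that the upper sets are open. The map $\mu \colon B\D \to \D$ which sends a point to the largest vertex of its carrier is a weak equivalence \cite{Mc}. Given $f \colon T \to B\D$ and $s$ large, each closed cell $\sigma \in P_s$ is mapped into the open star of some vertex. The vertices with this property form a chain; let $f_s(\sigma)$ be its minimum. Then $f_s \colon P_s \to \D$ is order-preserving and $\mu \circ Bf_s \leq \mu \circ f$, so $Bf_s \simeq f$. If $f = Bx$ for some $x \colon P_t \to \D$, then $f_s \leq xc$. Given a homotopy from $f$ to $f'$, we apply the same construction to the sets $\sigma \times J$, for short time intervals $J$, and obtain a zigzag of inequalities between $f_s$ and $f'_s$ for large $s$. This proves the lemma for finite posets.

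In general, Kan's functor $\mathrm{Ex}^{\infty}$ shows that every map $T \to B\D$ is homotopic to the realization of a functor on an iterated barycentric subdivision $\Sd^r P_1$. So surjectivity follows from the case of the finite poset $\Sd^r P_1$. Similarly, if $x, x' \colon P_t \to \D$ have homotopic realizations, then there is a functor $H \colon \Sd^r(P_t \times [1]) \to \D$ whose restrictions to the two ends are $H i_0 = x\lambda$ and $H i_1 = x'\lambda$, where $\lambda \colon \Sd^r P_t \to P_t$ is the last vertex map. By the case of finite posets, for large $s$ there is $g \colon P_s \to \Sd^r P_t$ with $\lambda g \sim c$ and $i_0 g \sim i_1 g$, where $\sim$ denotes equality in $\pi_0$. Then $xc \sim H i_0 g \sim H i_1 g \sim x'c$.
\end{proof}

Now let $\D$ be symmetric monoidal with $B\D$ group-like. Let $L_s(\D)$ be the Grothendieck group of the commutative monoid $\pi_0 \Fun(P_s,\D)$, and let
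$$\rho \colon L_s(\D) \to [T, B\D]$$
be the homomorphism given by realization. Besides $c^* \colon L_s \to L_{s+1}$, there is a homomorphism
$$m_! \colon L_{s+1}(\D) \to L_s(\D), \qquad (m_! x)(\sigma) = \bigoplus_{m(\tau) = \sigma} x(\tau).$$
Since $c$ maps $m^{-1}(\sigma)$ bijectively onto $m^{-1}(c\sigma)$, we have $m_! c^* = c^* m_!$. Moreover, $\rho c^* = \rho$ and $\rho m_! = \tr \circ \rho$, where $\tr$ is the transfer of the covering $Bm$ in the cohomology theory represented by $B\D$. The last identity is the definition of the transfer by means of the $E_{\infty}$-structure (see \cite{KP}, \cite[Chapter 4]{Ad}).

The collapse onto the top cell of $T$ is stably split, so it identifies $\pi_{\ell} B\D$ with a direct summand of $[T, B\D]$. A projection onto this summand is $\Pi = \prod_{j=1}^{\ell} (1 - e_j^*)$, where $e_j \colon T \to T$ replaces the $j$-th coordinate by $0$. The same formula defines an endomorphism $\Pi$ of $L_1(\D)$ which commutes with $\rho$. The transfer $\tr$ is the identity on $\pi_{\ell} B\D$, because an element of this summand has a representative supported in a small disk, on which $Bm$ is an orientation-preserving embedding. We put
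$$\Theta = m_! c^* \colon L_1(\D) \to L_1(\D).$$

\begin{lemma} \label{shortening}
With this notation, the following hold.
\begin{itemize}
\item[(a)] Every element of $\pi_{\ell} B\D$ is of the form $\rho(x)$ with $x \in L_1(\D)$.
\item[(b)] If $x \in L_1(\D)$ and $\rho(x) = 0$, then $\Theta^t x = 0$ for some $t$.
\item[(c)] The functor $L_1$ commutes with arbitrary products of symmetric monoidal categories.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{approximation}, $\colim_s L_s(\D) \cong [T, B\D]$. For (a), write the element as $\rho(y)$ with $y \in L_s(\D)$ and take $x = m_!^{s-1} y$. For (b), we have $(c^*)^t x = 0$ for some $t$, and $\Theta^t = m_!^t (c^*)^t$.

For (c), the map $L_1(\prod \D_i) \to \prod L_1(\D_i)$ is clearly surjective. Suppose that functors $x_i, x'_i \colon P_1 \to \D_i$ have the same class in $L_1(\D_i)$. Then there are a functor $u_i$ and a zigzag of natural transformations
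$$x_i \oplus u_i = y_0 \to z_1 \leftarrow y_1 \to \cdots \to z_N \leftarrow y_N = x'_i \oplus u_i,$$
where $N \geq 1$ depends on $i$. Taking the sum of its $N$ pieces, we obtain a zigzag
$$x_i \oplus v_i \to z_1 \oplus \cdots \oplus z_N \leftarrow x'_i \oplus v_i, \qquad v_i = u_i \oplus y_1 \oplus \cdots \oplus y_{N-1},$$
whose length is independent of $i$. The product of these zigzags shows that $(x_i)$ and $(x'_i)$ have the same class in $L_1(\prod \D_i)$.
\end{proof}

\subsection{Infinite products}

\begin{theorem} \label{products}
For every family of symmetric monoidal groupoids $\Sc_i$, the canonical map $K(\prod \Sc_i) \to \prod K(\Sc_i)$ is a weak equivalence.
\end{theorem}
\begin{proof}
Put $\D_i = \Sc_i^{-1}\Sc_i$ and $\D = \prod \D_i$, so that $B\D = K(\prod \Sc_i)$. The map in question is a map of group-like $H$-spaces, so it suffices to show that $\pi_{\ell} B\D \to \prod \pi_{\ell} B\D_i$ is bijective for each $\ell \geq 0$.

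Given $\alpha_i \in \pi_{\ell} B\D_i$, Lemma \ref{shortening}(a) and (c) provide $x = (x_i) \in L_1(\D)$ with $\rho(x_i) = \alpha_i$. Then $\rho(\Pi x)$ is a preimage of $(\alpha_i)$.

Let $\alpha \in \pi_{\ell} B\D$ be in the kernel, and write $\alpha = \rho(x)$ with $x = (x_i) \in L_1(\D)$. Since $\rho(\Theta x) = \tr(\alpha) = \alpha$, Lemma \ref{shortening}(b), applied to $\D$, gives an integer $t$ with $\Theta^{t+1} x = \Theta^t x$. Hence $\Theta^{t'} x_i = \Theta^t x_i$ for all $t' \geq t$ and all $i$. On the other hand, $\rho(x_i) = 0$, so $x_i$ is annihilated by some power of $\Theta$. It follows that $\Theta^t x_i = 0$ for all $i$. By Lemma \ref{shortening}(c) we have $\Theta^t x = 0$, and therefore $\alpha = \rho(\Theta^t x) = 0$.
\end{proof}

\section{Ultraproducts and the homology suspension}

\subsection{Recollections} \label{recollect-tower} We identify $H\ZZ$-modules with objects of the derived category of $\ZZ$. For such an object $C$, we write $D_k C = (C^{\otimes k})_{h\Sigma_k}$ for its $k$-th extended power. If $C$ is a bounded complex of torsion-free groups, then $D_k C$ is represented by $C^{\otimes k} \otimes_{\Sigma_k} W$, where $W$ is a free resolution of $\ZZ$ over $\ZZ[\Sigma_k]$.

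Let $G$ be a functor with $G(0) \simeq 0$, defined on spectra or on chain complexes, with values in chain complexes. Its cross effect is defined by the natural splitting
$$G(E \oplus E) \simeq G(E) \oplus G(E) \oplus \cross G(E).$$
We call $w \in H_*(G(E))$ \emph{primitive} if its image under the diagonal $E \to E \oplus E$ has trivial component in $\cross G(E)$. In this case,
\begin{equation} \label{additivity}
G(f+g)_* w = G(f)_* w + G(g)_* w \qquad \text{for all } f, g \colon E \to E'.
\end{equation}

For a spectrum $E$, the counit $\Sigma^{\infty}\Omega^{\infty} E \to E$ induces the \emph{homology suspension} $\sigma \colon \widetilde{H}_*(\Omega^{\infty} E;\Lambda) \to H_*(E;\Lambda)$. We will use the following properties of the Goodwillie tower of $\Sigma^{\infty}\Omega^{\infty}$.

\begin{theorem}[Goodwillie \cite{Go}, Kahn \cite{Ka}] \label{tower}
For $0$-connected spectra $E$, there is a natural filtration $\cdots \to F^2 E \to F^1 E = H\ZZ \wedge \Sigma^{\infty}\Omega^{\infty} E$ with the following properties.
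\begin{itemize}
\item[(a)] There are natural cofiber sequences $F^{k+1} E \to F^k E \to D_k(H\ZZ \wedge E)$, and for $k = 1$ the second map induces $\sigma$. The functor $F^k$ preserves filtered homotopy colimits, and $H_j(F^k E) = 0$ for $j < k$.
\item[(b)] If $E = \Sigma^{\infty} X$ for a connected based space $X$, then each map $F^k E \to F^1 E$ is split injective.
\item[(c)] The filtered object $\cross F^{\bullet} E$ is the tensor product of the filtered object $F^{\bullet} E$ with itself.
\end{itemize}
\end{theorem}
\begin{proof}
Let $F^k E$ be the smash product of $H\ZZ$ with the fiber of the map from $\Sigma^{\infty}\Omega^{\infty} E$ to its $(k-1)$-excisive approximation. For (a), see \cite{Go, AK}. Part (b) follows from the natural stable splitting of $QX$ into the extended powers of $X$ \cite{Ka}, which splits the tower. For (c), we have $\Omega^{\infty}(E \oplus E) \simeq \Omega^{\infty} E \times \Omega^{\infty} E$, so $\cross F^{\bullet}$ is obtained in the same way from the tower of the functor $E \mapsto (\Sigma^{\infty}\Omega^{\infty} E)^{\wedge 2}$. The product filtration of this functor has a $k$-homogeneous $k$-th layer, and its $k$-th term is $(kd-1)$-connected when $E$ is $(d-1)$-connected. Hence it is the filtration given by the tower (see also \cite{AK}).
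\end{proof}

We fix a non-principal ultrafilter $\omega$ on $\mathbb{N}$, and say that a statement holds \emph{for almost all $i$} if it holds on a member of $\omega$. The ultraproduct of a sequence of groups or chain complexes is $\prod_{\omega} C_i = \colim_{U \in \omega} \prod_{i \in U} C_i$. For spectra we use the corresponding homotopy colimit.

\subsection{Extended powers of an ultraproduct} A \emph{finite free complex} is a bounded complex of finitely generated free abelian groups. By the Smith normal form, it is a direct sum of \emph{elementary complexes}: copies of $\ZZ[j]$, and complexes $\ZZ x \to \ZZ y$ in degrees $j+1$ and $j$ with $\partial x = dy$, $d \geq 1$. We call $x$ a \emph{top generator} and $y$ a \emph{bottom generator} of order $d$. The generator of $\ZZ[j]$ is regarded as a bottom generator of order $0$. We can and do arrange that, for each $j$, the orders which occur are totally ordered by divisibility.

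\begin{lemma} \label{summand}
Let $C$ be a finite free complex. Any $t$ homogeneous elements of $C/r$ lie in $C'/r$ for some direct summand $C'$ of the complex $C$ of rank at most $4rt$.
\end{lemma}
\begin{proof}
It suffices to treat one element, since we can then continue with the component of the next element in a complementary summand. Group the generators which occur in the element according to their coefficient in $\ZZ/r$ and according to whether they are top or bottom generators. There are fewer than $2r$ groups, and they involve disjoint sets of elementary summands. So it is enough to show that the sum of the generators in one group lies in an elementary direct summand of the sum of the corresponding elementary complexes.

For a sum $\sum y_s$ of bottom generators of orders $d_s$, choose $s_0$ such that every $d_s$ divides $d_{s_0}$. We take the subcomplex spanned by $\sum y_s$ and, if $d_{s_0} \neq 0$, by $\sum (d_{s_0}/d_s) x_s$. For a sum $\sum x_s$ of top generators, choose $s_0$ such that $d_{s_0}$ divides every $d_s$, and take the subcomplex spanned by $\sum x_s$ and $\sum (d_s/d_{s_0}) y_s$. In both cases the subcomplex projects isomorphically onto the summand $s_0$, so it is a direct summand.
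\end{proof}

Let $C_i$, $i \in \mathbb{N}$, be finite free complexes concentrated in degrees $1, \dots, n$, and let $\bC = \prod_{\omega} C_i$. Sending a tensor of sequences to the sequence of tensors defines a comparison map
$$\theta \colon H_*(D_k \bC;\Lambda) \longrightarrow \textstyle\prod_{\omega} H_*(D_k C_i;\Lambda).$$
For $\Lambda = \ZZ$ this map need not be injective, but the following will suffice.

\begin{proposition} \label{injectivity}
The comparison map has the following properties.
\begin{itemize}
\item[(a)] For $\Lambda = \ZZ/r$, it is injective.
\item[(b)] For $\Lambda = \ZZ$ and $k \geq 2$, every primitive element in its kernel is zero.
\end{itemize}
\end{proposition}
\begin{proof}
(a) A cycle in $D_k \bC \otimes \ZZ/r$ involves only finitely many homogeneous elements of $\bC/r = \prod_{\omega} C_i/r$. By Lemma \ref{summand}, applied in each coordinate, these lie in $\bC'/r$, where $\bC' = \prod_{\omega} C'_i$ for direct summands $C'_i \subset C_i$ of bounded rank. There are only finitely many isomorphism types among the complexes $C'_i/r$. So there are a finite complex $V$ of free $\ZZ/r$-modules and isomorphisms $V \cong C'_i/r$, for almost all $i$, which induce an isomorphism $V \cong \bC'/r$. Our class comes from a class $y \in H_*(V^{\otimes k} \otimes_{\Sigma_k} W)$, and its $i$-th component is the image of $y$ under the map induced by the split injection $V \to C_i/r$. If almost all components vanish, then $y = 0$.

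\smallskip

(b) Let $w$ be primitive with $\theta(w) = 0$. By \eqref{additivity}, the map $D_k(2)$ sends $w$ to $2w$, while rationally it is multiplication by $2^k$. So $w$ is a torsion element. Its primary components are multiples of $w$, so we may assume that $p^a w = 0$ for a prime $p$.

\emph{Reduction to elementary complexes.} The class $w$ is the Bockstein of a class with coefficients in $\ZZ/p^a$. As in (a), it therefore comes from a retract $\bC' = \prod_{\omega} C'_i$ with $C'_i$ of bounded rank, and we may replace $\bC$ by $\bC'$. For almost all $i$, the elementary summands of $C_i$ then have the same number and lie in the same degrees. This decomposes $\bC$ as a finite direct sum. By \eqref{additivity}, $w$ is the sum of its projections to the summands, and each of these projections is primitive and lies in the kernel of $\theta$. So we may assume that either all $C_i$ are $\ZZ[j]$, or all $C_i$ are of the form $\ZZ x \to \ZZ y$ in degrees $j+1$ and $j$. Let $d_i \geq 0$ be the order of the bottom generator. Then $\bC \simeq A[j]$ with $A = \prod_{\omega} \ZZ/d_i$.

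\emph{Splitting of $A$.} The group $A/p$ has order at most $p$, and the $p^m$-torsion subgroup of $A$ is cyclic for each $m$. Hence the $p$-primary torsion subgroup $A_1 \subset A$ is finite cyclic or isomorphic to $\ZZ/p^{\infty}$. In both cases $A_{(p)} = A_1 \oplus A_2$, where $A_2$ is torsion-free and $A_2/p$ has order at most $p$. Localization at $p$ is injective on $p$-primary torsion, and after localization \eqref{additivity} gives
$$w = w_1 + w_2, \qquad w_e \in H_*(D_k(A_e[j])).$$
By (a), the reduction of $w$ modulo $p^m$ vanishes for all $m$. So $w_1$ and $w_2$ are torsion elements which are divisible by every power of $p$.

\emph{The class $w_2$ vanishes.} There is a mod $p$ equivalence to $A_2[j]$ from $0$ or from $\ZZ_{(p)}[j]$. It induces a mod $p$ equivalence $Y \to D_k(A_2[j])$, where the homology groups of $Y$ are finitely generated over $\ZZ_{(p)}$. The homology groups of the cofiber are rational vector spaces, so they admit no non-trivial maps to those of $Y$. Thus $H_*(Y)$ embeds in $H_*(D_k(A_2[j]))$ with torsion-free quotient. The torsion subgroup of the latter is therefore finite in each degree, and $w_2 = 0$.

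\emph{The class $w_1$ vanishes.} If $A_1$ is finite, then the homology groups of $D_k(A_1[j])$ are finite $p$-groups and $w_1 = 0$. Suppose that $A_1 \cong \ZZ/p^{\infty}$. Then, for each $m$, almost all $d_i$ are non-zero multiples of $p^m$. Let $M_m$ be the elementary complex with $\partial x = p^m y$. We have chain maps
$$M_m \to M_{m+1}, \ (x,y) \mapsto (x, py), \qquad M_m \to C_i, \ (x,y) \mapsto (x, (d_i/p^m) y),$$
the second one for almost all $i$. They induce a map $M_{\infty} := \colim_m M_m \to \bC$ which represents the inclusion $A_1[j] \to A[j]$. Each of the complexes $M = M_m, M_{\infty}, C_i$ is rationally acyclic and has a projection $M \to \ZZ[j+1]$ onto its top generator, and the displayed maps commute with these projections. So we obtain compatible homomorphisms
$$\lambda_M \colon H_e(D_k M)_{(p)} \cong H_{e+1}(D_k M;\ZZ/p^{\infty}) \longrightarrow H_{e+1}(D_k(\ZZ[j+1]);\ZZ/p^{\infty}).$$
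The projection $M_{\infty} \to \ZZ[j+1]$ has kernel $\ZZ[1/p][j]$, so it is a mod $p$ equivalence and $\lambda_{M_{\infty}}$ is an isomorphism. Now $w_1$ comes from some $M_m$, and $w$ is its image. Hence, for almost all $i$, the map $\lambda_{C_i}$ sends the $i$-th component of $\theta(w)$ to $\lambda_{M_{\infty}}(w_1)$. Since $\theta(w) = 0$, we conclude that $w_1 = 0$.
\end{proof}

\subsection{Surjectivity of the homology suspension} For each connected based space $X$, the map $\sigma \colon \widetilde{H}_*(QX) \to \widetilde{H}_*(X)$ has a section induced by $X \subset QX$. The next theorem says that preimages can be chosen uniformly in $X$.

\begin{theorem} \label{suspension}
Let $n \geq 1$, let $X_i$, $i \in \mathbb{N}$, be finite CW complexes of dimension at most $n$ with a single vertex, and let $z_i \in H_n(X_i;\Lambda)$. Then there are an infinite subset $U \subset \mathbb{N}$ and a class
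$$u \in H_n\Big(\prod_{i \in U} QX_i;\Lambda\Big)$$
such that $\sigma((\pr_i)_* u) = z_i$ for all $i \in U$.
\end{theorem}
\begin{proof}
Let $E_i = \Sigma^{\infty} X_i$, let $C_i$ be the reduced cellular chain complex of $X_i$, and put $\bE = \prod_{\omega} E_i$. Since $H\ZZ$ is of finite type, smashing with it commutes with products of connective spectra. Hence $H\ZZ \wedge \bE \simeq \bC$. We write $F^k = F^k \bE$ and claim that
\begin{equation} \label{claim}
H_j(F^k;\Lambda) \to H_j(F^1;\Lambda) \text{ is injective for all } j \text{ and } k.
\end{equation}

Let $w$ be in the kernel, where $k \geq 2$, and let $\overline{w}$ be its image in $H_j(D_k \bC;\Lambda)$. It suffices to show that $\overline{w} = 0$ for all such $k$ and $w$. Indeed, $w$ then lifts to an element of the kernel for $F^{k+1}$, and by iteration to $H_j(F^{k'};\Lambda)$ for all $k' \geq k$; this group is zero for $k' > j$.

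As $F^k$ preserves filtered homotopy colimits, the projections induce a map $H_j(F^k;\Lambda) \to \prod_{\omega} H_j(F^k E_i;\Lambda)$, which is compatible with the filtrations and with $\theta$. By Theorem \ref{tower}(b), it sends $w$ to zero. Hence $\theta(\overline{w}) = 0$. For $\Lambda = \ZZ/r$, Proposition \ref{injectivity}(a) now proves \eqref{claim}.

For $\Lambda = \ZZ$, we argue by induction on $j$, the case $j \leq 0$ being trivial. By the inductive hypothesis and the case already proved, the map $F^a \to D_a \bC$ is surjective on integral homology in degrees $\leq j$, and on mod $r$ homology in all degrees, for all $a$ and $r$. Homotopy classes of maps out of an elementary complex are integral or mod $r$ homology classes. Consequently, every map $Y \to D_a \bC$ from a finite free complex $Y$ concentrated in degrees $\leq j$ lifts to $F^a$.

Consider the filtration $\cross F^{\bullet} \simeq F^{\bullet} \otimes F^{\bullet}$ of Theorem \ref{tower}(c). Its $k$-th layer is the sum of the complexes $D_a \bC \otimes D_b \bC$ with $a + b = k$ and $a, b \geq 1$. Represent the two factors by free complexes concentrated in positive degrees. A cycle of degree $j+1$ in their tensor product then lies in $Y \otimes Y'$, where $Y$ and $Y'$ are finite free subcomplexes concentrated in degrees $\leq j$. By the previous paragraph, its class lifts to $F^a \otimes F^b$, and hence to $\cross F^k$. Thus $H_{j+1}(\cross F^k)$ surjects onto the homology of the $k$-th layer for every $k$. It follows that
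$$H_j(\cross F^k) \to H_j(\cross F^1)$$
is injective for every $k$. Since $w$ maps to zero in $H_j(F^1)$, this shows that $w$ is primitive. So $\overline{w}$ is primitive, and $\overline{w} = 0$ by Proposition \ref{injectivity}(b). This completes the proof of \eqref{claim}.

The case $k = 2$ of \eqref{claim} shows that
$$\sigma \colon H_n(\Omega^{\infty} \bE;\Lambda) \to H_n(\bE;\Lambda) \cong \textstyle\prod_{\omega} H_n(X_i;\Lambda)$$
is surjective. Since $\Omega^{\infty} \bE \simeq \hocolim_{U \in \omega} \prod_{i \in U} QX_i$, a preimage of $(z_i)$ is represented by a class $u$ on one of these products. We have $\sigma((\pr_i)_* u) = z_i$ for almost all $i$, hence for all $i \in U$ after shrinking $U$. Every member of $\omega$ is infinite.
\end{proof}

\begin{remark}
For $\Lambda = \ZZ/2$, Theorem \ref{suspension} also follows from known properties of the dual Brown--Gitler spectra \cite{BG}: these finite spectra carry a class which maps to every mod $2$ class of the given degree in a space, and they are retracts of suspension spectra by theorems of Goerss and Lannes (see \cite[Section 5]{Ku}). The argument above does not use these results, and it applies to integral classes in all degrees.
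\end{remark}

\section{Realization of cycles by finite coverings}

\subsection{Preliminaries on transfers} For a finite covering $p \colon \widehat{K} \to K$, we denote the transfer in homology by $p^! \colon H_n(K;\Lambda) \to H_n(\widehat{K};\Lambda)$. If $K$ is a closed $\Lambda$-oriented $n$-manifold, then $p^![K] = [\widehat{K}]$.

\begin{definition}
Let $K$ be a connected finite complex and $\kappa \in H_n(K;\Lambda)$. We say that $\kappa$ \emph{covers} a class $z \in H_n(X;\Lambda)$ if there are a finite covering $p \colon \widehat{K} \to K$, not necessarily connected, and a map $f \colon \widehat{K} \to X$ such that $f_* p^! \kappa = z$.
\end{definition}

If $\kappa$ covers $z$, then it covers the image of $z$ under any map. Since the transfer is natural for pullbacks of coverings, we also have the following: if $g \colon K' \to K$ is a map and $g_* \kappa' = \kappa$, then $\kappa'$ covers every class which is covered by $\kappa$.

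For a group $\Gamma$, let $\Sc_{\Gamma}$ be the groupoid of free $\Gamma$-sets with finitely many orbits, under disjoint union. The space $B\Sc_{\Gamma} \simeq \coprod_{d \geq 0} E\Sigma_d \times_{\Sigma_d} (B\Gamma)^d$ classifies finite coverings $p \colon \widehat{K} \to K$ together with a map $f \colon \widehat{K} \to B\Gamma$.

\begin{theorem}[Barratt--Priddy--Quillen, Segal \cite{Se}] \label{bpq}
There is an equivalence of infinite loop spaces $K(\Sc_{\Gamma}) \simeq Q(B\Gamma_+)$. If $K \to B\Sc_{\Gamma}$ classifies $(p,f)$, then the composite $K \to Q(B\Gamma_+)$ is adjoint to the stable map
$$\Sigma^{\infty} K_+ \xrightarrow{\tr_p} \Sigma^{\infty} \widehat{K}_+ \xrightarrow{f} \Sigma^{\infty} B\Gamma_+.$$
\end{theorem}
\begin{proof}
See \cite[Section 3]{Se}, and \cite{KP} or \cite[Chapter 4]{Ad} for the description of the transfer.
\end{proof}

Note that, in positive degrees, $\sigma \colon H_n(Q(B\Gamma_+);\Lambda) \to H_n(B\Gamma;\Lambda)$ is invariant under the translations of $Q(B\Gamma_+)$. Indeed, a translation changes the adjoint stable map by one which factors through the sphere spectrum.

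\subsection{The main result} We first prove the statement with multiplicity one.

\begin{theorem} \label{universal}
Let $n \geq 1$ and let $\Lambda$ be $\ZZ$ or $\ZZ/r$. There are a connected finite complex $K$ and a class $\kappa \in H_n(K;\Lambda)$ with the following property: for every path-connected space $X$ and every $z \in H_n(X;\Lambda)$, there are a connected finite covering $p \colon \widehat{K} \to K$ and a map $f \colon \widehat{K} \to X$ such that $f_* p^! \kappa = z$.
\end{theorem}
\begin{proof}
It is enough to find a class $\kappa$ which covers every $z$. For we can then replace $K$ by $K \vee S^1$ and extend any $d$-sheeted covering of $K$ by the connected $d$-sheeted covering of the circle. The resulting covering is connected, and $f$ extends over the new edges because $X$ is path-connected. (An empty covering gives $z = 0$, and can be replaced by the trivial covering and a constant map.)

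Suppose that there is no such class. Let $(K_1,\kappa_1), (K_2,\kappa_2), \dots$ be a list of all pairs, up to isomorphism, consisting of a connected finite simplicial complex and a homology class of degree $n$. For each $i$, there is a class $z_i$ in a path-connected space which is not covered by
$$\kappa_1 + \cdots + \kappa_i \in H_n(K_1 \vee \cdots \vee K_i;\Lambda).$$
Using the collapse maps onto the wedge summands, we see that
\begin{equation} \label{not-covered}
\kappa_j \text{ does not cover } z_i \text{ for } j \leq i.
\end{equation}
By the Kan--Thurston theorem \cite{KT}, every path-connected space receives a homology equivalence from the classifying space of a group. So we may assume that $z_i \in H_n(B\Gamma_i;\Lambda)$. This class comes from a finite subcomplex $X_i$ of the $n$-skeleton of the bar construction $B\Gamma_i$.

We apply Theorem \ref{suspension} to the complexes $X_i$, and compose with the infinite loop maps $QX_i \to Q(X_{i+}) \to Q(B\Gamma_{i+})$, of which the first is given by the stable splitting of $X_{i+}$. We obtain an infinite set $U$ and a class
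$$u \in H_n\Big(\prod_{i \in U} Q(B\Gamma_{i+});\Lambda\Big),$$
supported on one path component, with $\sigma((\pr_i)_* u) = z_i$ for all $i \in U$. By Theorems \ref{products} and \ref{bpq}, this product is weakly equivalent to $K(\Sc)$, where $\Sc = \prod_{i \in U} \Sc_{\Gamma_i}$.

By Theorem \ref{completion}, a translate of $u$ is the image of a class in $H_n(B\Sc;\Lambda)$. We may take this class to be supported on finitely many components of $B\Sc$, all of which map to the same component of $K(\Sc)$. After a further translation these components coincide. So there are an index $j$ and a map $g \colon K_j \to B\Sc$ such that $g_* \kappa_j$ maps to a translate of $u$.

For $i \in U$, the composite $K_j \to B\Sc \to B\Sc_{\Gamma_i}$ classifies a finite covering $p_i$ of $K_j$ and a map $f_i$ from its total space to $B\Gamma_i$. By Theorem \ref{bpq} and the translation invariance of $\sigma$,
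$$(f_i)_* p_i^! \kappa_j = \sigma((\pr_i)_* u) = z_i.$$
Since $U$ contains an index $i \geq j$, this contradicts \eqref{not-covered}.
\end{proof}

We can now answer \eqref{question}. Recall that $k(n)$ denotes the least positive integer such that $k(n)z$ is realizable for every integral class $z$ of degree $n$.

\begin{theorem} \label{main}
Let $n \geq 2$.
\begin{itemize}
\item[(a)] There is a closed connected oriented smooth $n$-manifold $M$ such that, for every path-connected space $X$ and every $z \in H_n(X;\ZZ)$, there are a connected finite covering $\widehat{M} \to M$ and a map $f \colon \widehat{M} \to X$ with
$$f_*[\widehat{M}] = k(n) z.$$
No manifold has this property with a smaller positive integer in place of $k(n)$.
\item[(b)] There is a closed connected smooth $n$-manifold $M$ such that, for every path-connected space $X$ and every $z \in H_n(X;\ZZ/2)$, there are a connected finite covering $\widehat{M} \to M$ and a map $f \colon \widehat{M} \to X$ with $f_*[\widehat{M}] = z$.
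\end{itemize}
\end{theorem}
\begin{proof}
(a) Let $(K,\kappa)$ be as in Theorem \ref{universal} for $\Lambda = \ZZ$. By the definition of $k(n)$, there are a closed oriented smooth manifold $M$ and a map $g \colon M \to K$ with $g_*[M] = k(n)\kappa$. After forming the connected sum of the components of $M$ and of some copies of $S^1 \times S^{n-1}$, we may assume that $M$ is connected and that $g$ is surjective on fundamental groups.

Given $z$, choose a connected finite covering $p \colon \widehat{K} \to K$ and a map $f' \colon \widehat{K} \to X$ with $f'_* p^! \kappa = z$. The pullback $\widehat{M} = M \times_K \widehat{K}$ is a connected finite covering of $M$. For the projection $\widehat{g} \colon \widehat{M} \to \widehat{K}$, we have
$$(f' \widehat{g})_*[\widehat{M}] = f'_* p^! g_*[M] = k(n) z.$$
The last assertion holds by the minimality of $k(n)$.

(b) The proof is the same, using Theorem \ref{universal} for $\Lambda = \ZZ/2$ and Thom's theorem that every mod $2$ class is realizable \cite{Th}.
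\end{proof}

\begin{corollary} \label{domination}
For every $n \geq 2$ and $\varepsilon > 0$, there is a closed connected oriented Riemannian $n$-manifold $M$, with sectional curvatures in $[-1-\varepsilon, -1]$, such that every closed connected oriented $n$-manifold receives a map of degree $k(n)$ from a connected finite covering of $M$. In particular, for $n \leq 6$, the manifold $M$ virtually $1$-dominates all closed connected oriented $n$-manifolds.
\end{corollary}
\begin{proof}
By Ontaneda's theorem \cite{On}, every closed oriented smooth manifold receives a map of degree one from a closed manifold with sectional curvatures in $[-1-\varepsilon,-1]$. Apply this to the manifold of Theorem \ref{main}(a). A map of degree one is surjective on fundamental groups, so connected coverings pull back to connected coverings. Finally, $k(n) = 1$ for $n \leq 6$.
\end{proof}

\section{Final Remarks}

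\subsection{Further questions} Our results leave two questions open.
\begin{itemize}
\item[(1)] For $n \geq 7$, is there a closed oriented $n$-manifold which virtually $1$-dominates all closed oriented smooth $n$-manifolds?
\item[(2)] Can the manifolds of Theorem \ref{main} be described explicitly?
\end{itemize}
An affirmative answer to (1) would follow, by the argument of Section 4, from a version of Theorem \ref{suspension} for oriented bordism. Our proof does not give this, because Lemma \ref{summand} depends on the decomposition of complexes of abelian groups into elementary ones, and we do not know a substitute for modules over $MSO$. Concerning (2), the proof of Theorem \ref{universal} is by contradiction and gives no bound for the size of $K$.

\subsection{Other URC-manifolds} \label{other-urc} Theorem \ref{main} implies that the multiplicity can be chosen independently of the class for \emph{every} URC-manifold $M'$. Indeed, a finite covering of $M'$ admits a map of some degree $d \neq 0$ to the manifold $M$ of Theorem \ref{main}(a). By pulling back coverings, we see that the finite coverings of $M'$ realize $d\,k(n) z$ for all $z$.

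The factor $d$ cannot be omitted in general. Let $n \geq 4$ and suppose that $M'$ is spin. Then the operation $Sq^2 \colon H^{n-2} \to H^n$ vanishes in the mod $2$ cohomology of every finite covering of $M'$. It does not vanish for $\mathbb{C}P^2 \times (S^1)^{n-4}$, so every map from such a covering to this manifold has even degree, whereas $k(n)$ is odd. This applies in particular to the Tomei manifolds, which are stably parallelizable \cite{Da}.

\end{document}
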